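\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\rH}{\mathrm H}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Lagrangian fibrations of O'Grady sixfolds and theta functions}
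\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the general Lagrangian fibration of OG6 type, giving a six-dimensional counterpart of the Laza--Sacc\`a--Voisin construction. The input is a principally polarized abelian fourfold with an automorphism of order four, which six theta functions map onto the Klein quadric. The planes in the quadric pull back to surfaces of irregularity three on the Kummer variety, and we prove that their Albanese varieties compactify to a manifold of OG6 type. Every Lagrangian fibration of OG6 type is bimeromorphic to a Tate--Shafarevich twist of one of these fibrations or of O'Grady's original one. We also compute the Hodge lattice, determine which twists have a section, and show that the fibration determines the fourfold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\colon Y\to\PP^n$ be a Lagrangian fibration of a compact hyperk\"ahler manifold, and let $\eta=f^*c_1(\OO(1))$. Regluing the fibers by translations produces a family $Y_s\to \PP^n$, $s\in\C$, of Tate--Shafarevich twists. They all have the same \emph{primitive Hodge lattice} $\eta^\perp/\Z\eta$. To describe all Lagrangian fibrations in a deformation class, one therefore needs a geometric model for each Hodge structure on this lattice. In this paper we construct such models for O'Grady's six-dimensional class.

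Let us first recall the other known classes. For K3 surfaces the models are the Weierstrass fibrations. For K3$^{[n]}$ type they are the Beauville--Mukai systems \cite{Mar14}, and for generalized Kummer type they come from curves on abelian surfaces \cite{Wie}. For the two O'Grady types, moduli spaces of sheaves on surfaces are one parameter short. For OG10, Laza, Sacc\`a and Voisin \cite{LSV} supplied the missing parameter using the intermediate Jacobians of the hyperplane sections of a cubic fourfold. Dutta, Mattei and Shinder \cite{DMS} then computed the primitive lattice and the twists of that fibration.

For OG6 the primitive lattice is $U^2\oplus\langle-2\rangle^2$, whose Hodge structures depend on four parameters. O'Grady's fibration over the linear system $|2\theta|$ on a principally polarized abelian surface \cite{OG,Rap} depends on three. To our knowledge, no construction of the general fibration has been given.

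\subsection{The construction}
Let $E=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and consider the four-dimensional family of period matrices
\[
\HH=\left\{\tau=\begin{pmatrix}X&tE\\-tE&X\end{pmatrix}\ :\ X={}^tX\in M_2(\C),\ t\in\C,\ \im\tau>0\right\}.
\]
Write vectors of $\C^4$ as $z=(z',z'')$ with $z',z''\in\C^2$. The abelian fourfold $B_\tau=\C^4/(\Z^4+\tau\Z^4)$ has a principal polarization $\Theta$ and an automorphism $j(z',z'')=(-z'',z')$. For $e,d\in\{0,1\}^2$ put
\[
\vartheta[e,d](z)=\sum_{n',n''\in\Z^2+e/2}(-1)^{d\cdot(n'+n'')}\exp\big(\pi i\,{}^tn\tau n+2\pi i\,n\cdot z\big).
\]
This is Riemann's theta function with characteristic $\big((e,e),(d,d)\big)$. We use the six functions with $e\cdot d$ odd:
\[
\begin{array}{lll}
\vartheta_1=\vartheta[10,10],&\vartheta_2=\vartheta[01,11],&\vartheta_3=\vartheta[11,01],\\[2pt]
\vartheta_1'=\vartheta[10,11],&\vartheta_2'=\vartheta[01,01],&\vartheta_3'=\vartheta[11,10].
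\end{array}
\]
They are even and satisfy $\sum\vartheta_k^2=\sum\vartheta_k'^{\,2}$. So they define a rational map from the Kummer variety to a smooth quadric,
\[
\psi\colon B_\tau/\pm1\dashrightarrow Q\subset\PP^5,\qquad z\mapsto\big(\vartheta_1(2z):\dots:\vartheta_3'(2z)\big).
\]
The planes in $Q$ form two rulings. Fix one of them, $P\simeq\PP^3$. For $b\in P$, let $S_b$ be the preimage of the plane $b$ in the complement of the base locus.

We call $\tau$ \emph{split} if it lies on certain explicit divisors in $\HH$ (Definition~\ref{def:split}). For such $\tau$ the pair $(B_\tau,\Theta)$ is a product. In particular, the next theorem applies whenever $(B_\tau,\Theta)$ is indecomposable.

\begin{alphtheorem}\label{thm:A}
Let $\tau\in\HH$ be non-split. Then $\psi$ is dominant, and for general $b$ the variety $S_b$ is an irreducible surface whose smooth projective models have irregularity three. Over a dense open subset of $P$, let $\Alb^0$ be the family of their Albanese varieties and $\Alb^1$ the family of their Albanese torsors. After shrinking this open subset, $\Alb^0$ and $\Alb^1$ compactify to Lagrangian fibrations
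\[
J_\tau\to P\qquad\text{and}\qquad M_\tau\to P
\]
on smooth projective hyperk\"ahler manifolds of OG6 type.
\end{alphtheorem}

\subsection{The twists, the sections and the Hodge lattice}
Together with O'Grady's, these fibrations account for the whole deformation class. No generality or projectivity assumption is needed.

\begin{alphtheorem}\label{thm:B}
Let $f\colon Y\to\PP^3$ be a Lagrangian fibration of a compact hyperk\"ahler manifold of OG6 type. Exactly one of the following holds.
\begin{enumerate}
\item $f$ is bimeromorphic to a twist of $J_\tau\to P$ for a non-split $\tau\in\HH$.
\item $f$ is bimeromorphic to a twist of O'Grady's fibration $\widetilde K_{(0,2\theta,-2)}(A)\to|2\theta|$ for a principally polarized abelian surface $(A,\theta)$.
\end{enumerate}
In the first case, $f$ determines $(B_\tau,\Theta)$ up to isomorphism.
\end{alphtheorem}

In \S\ref{sec:lattice} we define an explicit Hodge lattice $T_\tau$ of rank six, embedded in $\rH^2(B_\tau,\Z)$, with period $\sigma_\tau$. Its analytic Brauer group is $\Br_{\rm an}(T_\tau)=\C/(\sigma_\tau,T_\tau)$. It takes the place of the primitive cohomology of the cubic fourfold.

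\begin{alphtheorem}\label{thm:C}
Let $\tau\in\HH$ be non-split.
\begin{enumerate}
\item The primitive lattice of $J_\tau$ is $T_\tau$, and there is a Hodge isometry $\rH^2(J_\tau,\Z)\simeq U\oplus T_\tau$.
\item The twist $(J_\tau)_s$ has a meromorphic section if and only if $s=0$ in $\Br_{\rm an}(T_\tau)$.
\item $M_\tau$ is a twist $(J_\tau)_s$ with $2s=0$ in $\Br_{\rm an}(T_\tau)$. If $T_\tau$ has no nonzero Hodge class, then $s\ne0$ there.
\item If $T_\tau$ has no nonzero Hodge class, then $J_\tau$ also compactifies the relative $\Pic^0$ of the Lagrangian surfaces $S_b/G\subset (B_\tau/G)/\pm1$, where $G=\ker(1-j)$.
\end{enumerate}
\end{alphtheorem}

Thus $M_\tau$ is an analog, of order two, of Voisin's twist of order three \cite{Voi18}. Part (4) says that $J_\tau$ is a Donagi--Markman system \cite{DM} on a Kummer fourfold.

We prove Theorem~\ref{thm:A} by starting from the sixfold and recovering the theta functions. There are three steps.
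\begin{enumerate}
\item \emph{A fibration and a contraction.} From the period $\sigma_\tau$ we obtain a manifold $M$ with both a Lagrangian fibration and a contraction of a divisor $\Sigma$ onto a Kummer fourfold (Proposition~\ref{prop:chamber}).
\item \emph{The integral structure.} We identify this fourfold with $B_\tau/\pm1$, including its polarization (Proposition~\ref{prop:sing}).
\item \emph{Lines in the base.} The rational curves contracted in $\Sigma$ map to lines in $\PP^3$. The Pl\"ucker coordinates of these lines turn out to be the six theta functions (Theorem~\ref{thm:plucker}). This makes $S_b$ birational to an ample divisor in the fiber over $b$.
\end{enumerate}

\subsection{Comparison to other works}

\subsubsection*{Abelian fourfolds of Weil type}
The idea of mapping these fourfolds to a quadric in $\PP^5$ by theta functions, and of pulling back the rulings, is due to van Geemen \cite{vG}. He used it to prove that their Weil classes are algebraic. We reprove the few theta identities that we need. What is new here is the relation between the Albanese varieties of the resulting surfaces and OG6.

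\subsubsection*{Singular O'Grady sixfolds}
Floccari and Fu \cite{FF} showed that the singular locus of a projective singular OG6 variety is the Kummer variety of a fourfold of Weil type, and determined that fourfold up to isogeny; see also \cite{vGR}. We need an integral refinement of their result. Theorem~\ref{thm:A} goes in the opposite direction and builds the sixfold from the fourfold. We rely throughout on the work of Mongardi and Rapagnetta \cite{MR}.

\subsubsection*{Classification up to twists}
Deducing a classification up to twists from the Torelli theorem is Markman's method \cite{Mar14}. For OG10 see \cite[\S1.3]{DMS} and \cite[\S3]{HS}. Theorem~\ref{thm:C} is modeled on the main results of \cite{DMS}. Its last part agrees with Kim's description of the dual fibration \cite{Kim}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects known results. Section~\ref{sec:fourfolds} treats the theta functions and the lattice $T_\tau$. In \S\ref{sec:M} we construct $M_\tau$. In \S\ref{sec:twists} we study its twists and prove the three theorems.

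\subsection*{Notation and conventions}
We work over $\C$, and $U$ is the hyperbolic plane. The divisibility of a vector $w$ in a lattice $\Lambda$ is the positive generator of $(w,\Lambda)$. Two fibrations are bimeromorphic if there is a bimeromorphic map between them covering an isomorphism of the bases. Albanese and Picard varieties are those of smooth projective models.

\section{Preliminaries}\label{sec:prelim}

We recall what we need about smooth and singular O'Grady sixfolds, and deduce a Torelli statement for their fibrations (Lemma~\ref{lem:torelli}).

\subsection{Manifolds of OG6 type}
For $Y$ of OG6 type, $\rH^2(Y,\Z)\simeq U^3\oplus\langle-2\rangle^2$ and $\int_Y y^6=60(y,y)^3$ \cite{Rap}. A \emph{wall} is a class in $\NS(Y)$ of square $-2$, or of square $-4$ and divisibility two.

\begin{theorem}[\cite{MR}, together with {\cite{Mar11,Mat17}}]\label{thm:MR}\leavevmode
\begin{enumerate}
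\item A Hodge isometry between the second cohomology lattices of two manifolds of OG6 type which takes a K\"ahler class to a K\"ahler class is induced by an isomorphism.
\item The K\"ahler cone is one of the chambers cut out in the positive cone by the walls. The closure of the birational K\"ahler cone is the closure of one of the chambers cut out by the walls of divisibility two.
\item For a Lagrangian fibration $f\colon Y\to\PP^3$, the class $\eta=f^*c_1(\OO(1))$ is primitive. If $Y$ is projective, every primitive isotropic nef class arises in this way.
\end{enumerate}
\end{theorem}

Reflections in walls of divisibility two are integral Hodge isometries. So (2) and the surjectivity of the period map have the following consequence. Given a period and a real $(1,1)$-class $\kappa$ of positive square, orthogonal to no wall, there is a marked manifold with that period on which $\kappa$ is K\"ahler.

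A primitive isotropic vector $\eta$ has divisibility one, because the discriminant form has no nonzero isotropic element. By Eichler's criterion, $\eta$ lies in a summand $U$ and $\eta^\perp/\Z\eta\simeq U^2\oplus\langle-2\rangle^2$.

\subsection{Twists}
Let $f\colon Y\to\PP^3$ be a Lagrangian fibration. By \cite{Mat16}, $f$ deforms along all small deformations of $Y$ on which $\eta$ stays of type $(1,1)$, and restriction of $\rH^2(Y,\R)$ to a smooth fiber has kernel $\eta^\perp$.

Suppose that $Y$ is projective, and fix a symplectic form $\sigma$. By a \emph{twist} of $f$ we mean a member of the family $Y_s\to\PP^3$, $s\in\C$, which parametrizes the connected component of the Tate--Shafarevich group. Each $Y_s$ is a hyperk\"ahler manifold, with period $\sigma+s\eta$ under parallel transport. Over the regular values of $f$, all the $Y_s$ are torsors under the same family of abelian varieties. See \cite{AR,SV} and \cite[\S6.1]{DMS}.

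\begin{lemma}\label{lem:torelli}
Let $f\colon Y\to\PP^3$ and $f'\colon Y'\to\PP^3$ be Lagrangian fibrations of OG6 type.
\begin{enumerate}
\item If a Hodge isometry $\rH^2(Y,\Z)\to\rH^2(Y',\Z)$ takes $\eta$ to $\eta'$, then $f$ and $f'$ are bimeromorphic.
\item If $Y$ is projective and the primitive lattices are Hodge isometric, then $f'$ is bimeromorphic to a twist of $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The isometry matches the positive cones. Compose it with a product $r$ of reflections in walls of divisibility two, so that it matches the closed birational K\"ahler cones. Both $\eta'$ and $r\eta'$ then lie in one closed chamber of the reflection group, so $r\eta'=\eta'$. By Theorem~\ref{thm:MR}, the composite is induced by a bimeromorphic map. This map identifies the linear systems $|\eta|$ and $|\eta'|$.

(2) Using the summands $U$, lift the given isometry to an isometry $\rH^2(Y,\Z)\to\rH^2(Y',\Z)$ taking $\eta$ to $\eta'$. The period of $Y'$ pulls back to a multiple of $\sigma+s\eta$ for some $s$. Apply (1) to $Y_s$ and $Y'$.
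\end{proof}

\subsection{Singular OG6 varieties}\label{sec:singular}
A \emph{singular OG6 variety} is a K\"ahler locally trivial deformation $K$ of O'Grady's moduli space $K_{(2,0,-2)}(A)$. The following facts are in \cite{LS}, \cite[\S2]{MRS} and \cite[\S3]{FF}.

The singular locus of $K$ is $Z=B/\pm1$, where $B$ is a complex torus of dimension four which varies holomorphically in local families. We write $\nu\colon B\to K$ for the induced map, and $Z^\circ$ for the smooth locus of $Z$. The blow-up $\pi\colon M\to K$ of $Z$ is of OG6 type. Its exceptional divisor $\Sigma$ is irreducible, and
\[
\rH^2(M,\Z)=\rH^2(K,\Z)\oplus\Z a,\qquad [\Sigma]=2a,\qquad (a,a)=-2 .
\]
The restriction $\Sigma^\circ\to Z^\circ$ of $\pi$ is a smooth $\PP^1$-fibration. The fibers over the $256$ remaining points of $Z$ are quadric threefolds, along which $\Sigma$ has transversal $A_1$ singularities.

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{BL}}]\label{thm:BL}
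Let $\pi\colon M\to K$ be a resolution of a symplectic variety by a hyperk\"ahler manifold.
\begin{enumerate}
\item The morphism $\pi$ deforms along the small deformations of $M$ on which the classes of contracted curves stay Hodge, and the induced deformations of $K$ are locally trivial.
\item If $b_2(K)>4$, the period map is surjective on the connected component of the moduli space of marked locally trivial deformations containing a given marking of $K$.
\end{enumerate}
\end{theorem}

\section{Abelian fourfolds with six vanishing theta constants}\label{sec:fourfolds}

This section consists of explicit computations on $B_\tau$. We characterize the linear system defining $\psi$ and introduce the lattice $T_\tau$.

\subsection{The map to the quadric}
Let $W_\tau\subset\rH^0(B_\tau,\OO(4\Theta))$ be the span of the six functions $\vartheta_k(2z)$ and $\vartheta'_k(2z)$. Let
\[
g(z_1,z_2,z_3,z_4)=(-z_3,z_2,z_1,z_4),\qquad \tau^g=g\,\tau\,{}^tg .
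\]
Then $\tau^g\in\HH$ is obtained from $\tau$ by the substitution $(X_{12},t)\mapsto(t,-X_{12})$, and $g$ induces a polarized isomorphism $B_\tau\to B_{\tau^g}$.

\begin{lemma}\label{lem:theta}\leavevmode
\begin{enumerate}
\item The functions $\vartheta_k,\vartheta_k'$ are even and vanish at $0$, and $\sum_k(\vartheta_k^2-\vartheta_k'^{\,2})=0$.
\item $W_\tau$ has dimension six. For $\tau$ in a dense open subset of $\HH$, it is the space of all even sections of $\OO(4\Theta)$ which vanish on $B_\tau[2]$.
\item Under $g$, the maps $\psi$ for $\tau$ and for $\tau^g$ differ by an automorphism of $Q$ which exchanges the two rulings.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The substitution $n\mapsto jn$ preserves ${}^tn\tau n$ and changes $n'+n''$ by $e$ modulo $2$. So $\vartheta[e,d](jz)=-\vartheta[e,d](z)$ when $e\cdot d$ is odd. This gives the first two claims.

Now square the series, using the sum $u$ and the difference $v$ of the two summation indices. We get
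\[
\vartheta[e,d](z)^2=\sum_{u\in\Z^4}(-1)^{d\cdot(u'+u'')}\,c(u'+e,u''+e)\exp\big(\tfrac{\pi i}2\,{}^tu\tau u+2\pi i\,u\cdot z\big),
\]
where $c(v_0)=\sum_{v\equiv v_0\,(2)}\exp(\frac{\pi i}2\,{}^tv\tau v)$. Invariance under $j$ gives $c(v',v'')=c(v'',v')$.

Write $\vartheta_k=\vartheta[e_k,d_k]$ and $\vartheta_k'=\vartheta[e_k,d_k']$, with $k$ modulo $3$. Fix $u$, and let $m=u'+u''$ modulo $2$. The number $(-1)^{d_k\cdot m}-(-1)^{d'_k\cdot m}$ is $2$ for $m=e_{k+1}$, is $-2$ for $m=e_{k-1}$, and is $0$ otherwise. So $u$ contributes nothing to $\sum_k(\vartheta_k^2-\vartheta_k'^{\,2})$ if $m=0$. If $m=e_l$, its coefficient is
\[
2c(u'+e_{l-1},u''+e_{l-1})-2c(u'+e_{l+1},u''+e_{l+1}).
\]
Since $e_{l+1}\equiv e_{l-1}+u'+u''$, the two arguments differ by exchanging their halves, and the coefficient is zero.

(2) The space $\rH^0(\OO(4\Theta))$ has the classical basis $\theta_m(2z)$, where $m$ runs over the $256$ half-integer characteristics. At a point $\lambda/2$ of $B_\tau[2]$, these functions take the values $\chi_m(\lambda)\theta_m(0)$ up to a common nonzero factor. Here the $\chi_m$ are the distinct characters of $B_\tau[2]$. Hence the even sections vanishing on $B_\tau[2]$ are spanned by the $\theta_m(2z)$ with $m$ even and $\theta_m(0)=0$.

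It remains to see that only our six even theta constants vanish identically on $\HH$. Take $t=0$, and let $X$ be the period matrix of a smooth curve of genus two. An even characteristic is a pair $m=(m',m'')$ of genus two characteristics of equal parity. The constant $\theta_m(0)=\theta_{m'}(0)\theta_{m''}(0)$ is nonzero unless both are odd. In the odd case, termwise differentiation gives
\[
2\pi i\,\partial_t\theta_m(0)\big|_{t=0}=\det\big(\nabla\theta_{m'}(0),\nabla\theta_{m''}(0)\big).
\]
The six odd gradients correspond to the six Weierstrass points, so they are pairwise independent. Thus the derivative is nonzero unless $m'=m''$.

(3) Substituting $n\mapsto gn$ gives $\vartheta[e,d](gz,\tau^g)=\pm\vartheta[e,d](z,\tau)$. The sign is negative exactly when the first coordinates of $e$ and $d$ are both $1$, that is, for $\vartheta_1,\vartheta_1',\vartheta_3'$. This is an orthogonal transformation of determinant $-1$, so it exchanges the rulings.
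\end{proof}

\subsection{The Hodge lattice}\label{sec:lattice}
Let $N$ be the free abelian group with basis $x_1,x_2,y_1,y_2$. We omit wedge signs, and give $\bigwedge^2N\simeq U^3$ the intersection form with $\int x_1y_1x_2y_2=1$. Put
\[
L=\textstyle\bigwedge^2N\oplus\Z\zeta,\qquad(\zeta,\zeta)=-2,\qquad \theta=x_1y_1+x_2y_2,\qquad\delta=x_1y_1-x_2y_2 .
\]
The orthogonal complement of $\theta$ in $L$ is
\[
T=\langle x_1x_2,\,y_1y_2\rangle\oplus\langle x_1y_2,\,x_2y_1\rangle\oplus\Z\delta\oplus\Z\zeta\simeq U^2\oplus\langle-2\rangle^2 .
\]
For $\tau\in\HH$, let $T_\tau$ be the Hodge structure on $T$ with period
\begin{equation}\label{eq:period}
\sigma_\tau=x_1x_2+X_{22}\,x_1y_2-X_{11}\,x_2y_1+X_{12}\,\delta-t\,\zeta+(\det X-t^2)\,y_1y_2 .
\end{equation}
We have $(\sigma_\tau,\sigma_\tau)=0$ and $(\sigma_\tau,\overline\sigma_\tau)=4\big(\det\im X-(\im t)^2\big)$. The condition $\im\tau>0$ says that this number and $\im X_{11}$ are positive. So \eqref{eq:period} is the usual tube domain parametrization of one of the two components of the period domain of $T$. An isometry of $T$ exchanges the components. Hence the primitive lattice of any fibration of OG6 type is Hodge isometric to some $T_\tau$.

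The isometry $\delta\mapsto\zeta$, $\zeta\mapsto-\delta$ identifies $T_\tau$ with $T_{\tau^g}$. It induces the only nontrivial isometry of the discriminant form of $T$.

Real coordinates $z=x+\tau y$ identify $\rH^1(B_\tau,\Z)$ with $N\oplus N$. We mark the two summands by one and two primes. Define an injective map $\rho\colon L\to\bigwedge^2(N\oplus N)$ by
\begin{equation}\label{eq:rho}
\rho(\alpha)=\alpha'+\big((\alpha,\theta)\theta-\alpha\big)''\quad\big(\alpha\in\textstyle\bigwedge^2N\big),\qquad
\rho(\zeta)=\sum_k(x_k'y_k''+x_k''y_k').
\end{equation}

\begin{lemma}\label{lem:rho}
We have $\rho(\theta)=\Theta$ and
\[
\rho(\sigma_\tau)=\omega:=dz_1\wedge dz_2-dz_3\wedge dz_4 .
\]
The map $\rho\colon T_\tau\to\rH^2(B_\tau,\Z)$ is a morphism of Hodge structures. Moreover $\int\rho(y)^4=6(y,y)^2$ for all $y\in L_\C$.
\end{lemma}

\begin{proof}
The first equality is clear. Put $\xi_k=x_k+\sum_lX_{kl}y_l$, so that $\sigma_\tau=\xi_1\xi_2-t^2y_1y_2-t\zeta$. The classes of $dz_1,\dots,dz_4$ are
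\[
\xi_1'+ty_2'',\qquad \xi_2'-ty_1'',\qquad \xi_1''-ty_2',\qquad \xi_2''+ty_1' .
\]
Therefore
\[
\omega=(\xi_1\xi_2-t^2y_1y_2)'-(\xi_1\xi_2-t^2y_1y_2)''-t\sum_k(\xi_k'y_k''+\xi_k''y_k').
\]
The last sum is $\rho(\zeta)$ because $X$ is symmetric, so $\omega=\rho(\sigma_\tau)$. The space $F^1T_\tau$ is spanned by $\sigma_\tau$ and its derivatives in $\tau$. By Griffiths transversality, $\rho$ maps it to $F^1\rH^2(B_\tau,\C)$. Hence $\rho$ is a morphism of Hodge structures.

Finally, $\rho$ is equivariant for $\mathrm{Sp}(N_\C,\theta)$, and a general $y$ is conjugate to some $p\theta+q\delta+r\zeta$. For this element, \eqref{eq:rho} gives $\int\rho(y)^4=4!\,(p^2-q^2-r^2)^2=6(y,y)^2$.
\end{proof}

\begin{definition}\label{def:split}
A point $\tau\in\HH$ is \emph{split} if $T_\tau$ contains a Hodge class of square $-2$ and divisibility two in $T$.
\end{definition}

The split points form a locally finite union of hypersurfaces. So the non-split locus is open and connected. It is preserved by $\tau\mapsto\tau^g$.

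\begin{lemma}\label{lem:split}
If $\tau$ is split, then $(B_\tau,\Theta)$ is decomposable, and $T_\tau\simeq T_{\tau_0}$ for a point $\tau_0$ with $t=0$.
\end{lemma}

\begin{proof}
Let $x$ be a class as in Definition~\ref{def:split}. The discriminant form shows that $x\equiv\delta$ or $x\equiv\zeta$ modulo $2T$. Replacing $\tau$ by $\tau^g$ exchanges the two cases, so we may assume whichever is convenient.

If $x\equiv\zeta$, Eichler's criterion gives an isometry taking $x$ to $\zeta$ and preserving the components of the period domain. This proves the second claim.

If $x\equiv\delta$, then $(\theta\pm x)/2\in L$. By Lemma~\ref{lem:rho}, the $(1,1)$-classes $\rho(\theta+rx)$ are nondegenerate for real $|r|<1$. They are therefore positive, as they are for $r=0$. So $\Theta$ is the sum of the two nonzero integral nef classes $\rho((\theta\pm x)/2)$. Such classes are represented by effective divisors. Hence the theta divisor is reducible and $(B_\tau,\Theta)$ is a product \cite[\S4.3]{BiL}.
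\end{proof}

\section{The OG6 fibration associated to an abelian fourfold}\label{sec:M}

Throughout this section $\tau$ is non-split. We construct $M_\tau$ from its period and then identify its fibers. The main results are Theorems~\ref{thm:plucker} and~\ref{thm:albanese}.

\subsection{A fibration and a contraction}
Let $\Lambda=L\oplus\Z a$ with $(a,a)=-2$. This is the OG6 lattice, and we give it the period $\sigma_\tau$. The class
\[
\eta=\theta-a
\]
is primitive and isotropic, and $\eta^\perp=\Z\eta\oplus T$.

\begin{proposition}\label{prop:chamber}
There is a marked projective manifold $M$ of OG6 type with period $\sigma_\tau$ which has
\begin{enumerate}
\item a Lagrangian fibration $f\colon M\to\PP^3$ with class $\eta$;
\item a birational contraction $\pi\colon M\to K$ of relative Picard number one, such that $L$ is orthogonal to the contracted curves and $-a$ is $\pi$-ample.
\end{enumerate}
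Moreover $\theta$ is nef on $M$.
\end{proposition}

\begin{proof}
Let $w$ be a wall, and put $m=(w,\theta)$ and $n=(w,\eta)$. Write $w=\frac m2\theta+ka+x$ with $x\in T^\vee$. Then $n=m+2k$ and
\[
(w,w)=mn-\tfrac12n^2+(x,x).
\]
The class $x$ has type $(1,1)$, so $(x,x)<0$ unless $x=0$.

We claim that $mn\ge0$. Suppose that $mn<0$. If $m$ and $n$ are even, then $(w,w)\le-6$, which is impossible. If they are odd, then $w$ has divisibility one, so $(w,w)=-2$. This forces $|m|=|n|=1$ and $(x,x)=-\frac12$. Then $2x$ shows that $\tau$ is split, a contradiction.

We also claim that if $m=0$, then $w=\pm a$ or $w\in T$. Here $x\in T$. If $k\ne0$ and $x\neq0$, then $(w,w)=-4$ and $(x,x)=-2$. So $w$ has divisibility two, and $x$ shows that $\tau$ is split, again a contradiction.

Choose a Hodge class $v\in T$ orthogonal to none of the finitely many walls in $T$; take $v=0$ if there are none. By the first claim, the walls orthogonal to $\theta+\eta$ lie in $T$. So for small $\varepsilon>0$, the class $\kappa=\theta+\eta+\varepsilon v$ lies in a chamber whose closure contains $\theta+\eta$. Let $M$ be a marked manifold on which $\kappa$ is K\"ahler. It is projective, since we can take $\varepsilon$ rational. By the first claim, $\theta$ and $\eta$ are nef. Theorem~\ref{thm:MR}(3) now gives $f$.

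For small rational $\varepsilon>0$, the class $\theta+\varepsilon v$ is nef and big. By the second claim, the only walls orthogonal to it are $\pm a$. Near this class, the nef cone is therefore the half-space $(a,-)\ge0$. The base point free theorem gives $\pi$.
\end{proof}

\subsection{The singular locus}
We first compute the restriction map $\nu^*$ on O'Grady's moduli space. Let $(A,\theta)$ be a very general principally polarized abelian surface. Identify $\rH^1(A,\Z)$ with $N$, and identify $\widehat A$ with $A$ by $\theta$. For $K_0=K_{(2,0,-2)}(A)$ we have $B=A\times\widehat A$ and
\[
\nu(p,\mathcal L)=(I_p\otimes\mathcal L)\oplus(I_{-p}\otimes\mathcal L^{-1}).
\]

\begin{lemma}\label{lem:OG}
There is an isometry $\mu_0\colon\rH^2(K_0,\Z)\to L$ with $\nu^*=2\rho\circ\mu_0$.
\end{lemma}

\begin{proof}
The orthogonal complement of $(2,0,-2)$ in the Mukai lattice is $L$, with $\zeta=(1,0,1)$. By \cite[Theorem 1.7]{PR}, the Mukai homomorphism extends from the stable locus to an isometry $\lambda\colon L\to\rH^2(K_0,\Z)$. For algebraic $y$, the class $\lambda(y)$ is that of a determinant line bundle. We fix its sign so that its pullback to the base of any family $\mathcal E$ of semistable sheaves is the degree two part of $-\int_A\ch(\mathcal E)\,y$.

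The map $\nu$ classifies $\mathcal F\oplus(-1_B)^*\mathcal F$, where $\ch\mathcal F=(1-[\Delta])e^{\mathcal P}$. Here $\Delta$ is the diagonal and $\mathcal P=\sum(x_k'y_k''+x_k''y_k')$ is the Poincar\'e class. Thus for algebraic $\alpha\in\rH^2(A,\Z)$,
\[
\tfrac12\nu^*\lambda(\alpha)=\alpha'-\Big(\int_A\alpha\,\mathcal P^2/2\Big)'',\qquad \tfrac12\nu^*\lambda(\zeta)=\mathcal P .
\]
Expanding $\mathcal P^2$ gives $-\int_A\alpha\,\mathcal P^2/2=(\alpha,\theta)\theta-\alpha$. So $\nu^*\lambda=2\rho$ on algebraic classes.

Both sides are locally constant when $(A,\theta)$ is deformed. The classes which become algebraic on some small deformation span $\rH^2(A,\Q)$. So the equality holds on all of $L$, and we take $\mu_0=\lambda^{-1}$.
\end{proof}

Let $\mathfrak N$ be the connected component of $(K_0,\mu_0)$ in the marked moduli space. By parallel transport, every $(K',\mu')\in\mathfrak N$ admits an identification $\rH^1(B',\Z)\simeq N\oplus N$ under which $\nu^*=2\rho\circ\mu'$.

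\begin{proposition}\label{prop:sing}
In Proposition~\ref{prop:chamber}, $K$ is a singular OG6 variety, $\pi$ is the blow-up of its singular locus $B/\pm1$, and $[\Sigma]=2a$. Let $\gamma$ be an isometry of $L$ which fixes $\theta$ and takes $\sigma_\tau$ to a multiple of $\sigma_{\tau'}$, where $\tau'\in\HH$. Then there is an isomorphism $B\simeq B_{\tau'}$ under which $\nu^*=2\rho\circ\gamma$. In particular, we may identify $B$ with $B_\tau$ so that
\[
\nu^*\theta=2\Theta,\qquad \nu^*\sigma_\tau=2\omega .
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:BL}(1), $\pi$ has a small deformation $M_1\to K_1$ with $\NS(M_1)=\Z a$. Let $\sigma_1\in L_\C$ be its period. By Theorem~\ref{thm:BL}(2), some $(K',\mu')\in\mathfrak N$ has period $\gamma(\sigma_1)$. Let $M'\to K'$ be its resolution, with exceptional class $2a'$.

Define a Hodge isometry $\rH^2(M_1,\Z)\to\rH^2(M',\Z)$ by $a\mapsto a'$ and by $\epsilon\,\mu'^{-1}\gamma$ on $L$. Choose the sign $\epsilon$ so that the positive cones correspond. The two K\"ahler cones are the halves of the positive cones on which $a$ and $a'$ are positive. So the isometry is induced by an isomorphism $M_1\simeq M'$. Both $M_1\to K_1$ and $M'\to K'$ are projective morphisms with connected fibers onto normal K\"ahler spaces, and both contract every curve. Hence $K_1\simeq K'$, and so $(K,\epsilon\gamma)\in\mathfrak N$.

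The two crepant resolutions $M$ and $\mathrm{Bl}_ZK$ are isomorphic in codimension one. So the exceptional divisor $\Sigma$ of $\pi$ is orthogonal to $L$ and has square $-8$. Being effective, it has class $2a$. The divisor $-\Sigma$ is ample over $K$ on both resolutions, so they coincide.

We can now identify $\rH^1(B,\Z)$ with $N\oplus N$ so that $\nu^*=2\epsilon\rho\circ\gamma$. The class $\rho(\sigma_{\tau'})$ has type $(2,0)$ on $B$. By Lemma~\ref{lem:rho}, it is a nondegenerate holomorphic form on $B_{\tau'}$. Its kernel in $\rH_1(B,\C)$ has dimension four, so it is the antiholomorphic tangent space of both tori. Hence $B=B_{\tau'}$. Finally, $\nu^*\theta=2\epsilon\Theta$ is nef, so $\epsilon=1$.
\end{proof}

\subsection{The exceptional divisor as a family of lines}
Let $\sigma$ be the symplectic form on $M$ with class $\sigma_\tau$. The form $\omega$ descends to $Z^\circ$ and extends to a resolution of $Z$. On a resolution of $\Sigma$, the holomorphic forms $\sigma$ and $2\pi^*\omega$ have the same class, by Proposition~\ref{prop:sing}. Therefore
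\begin{equation}\label{eq:forms}
\sigma|_{\Sigma^\circ}=2\pi^*\omega .
\end{equation}
Write $F_b=f^{-1}(b)$ and $\Sigma_b=\Sigma\cap F_b$.

\begin{lemma}\label{lem:ample}
For general $b$, the surface $\Sigma_b$ is an irreducible ample divisor in $F_b$, with at worst Du Val singularities. The inclusion identifies $F_b$ with its Albanese torsor. The set $\Sigma_b\setminus\Sigma^\circ$ is finite.
\end{lemma}

\begin{proof}
Since $(a,\eta)=2>0$, the class $a|_{F_b}$ is a positive multiple of the restriction of a K\"ahler class. So $\Sigma_b$ is ample. It is a general fiber of $\Sigma\to\PP^3$, so it has canonical singularities, as $\Sigma$ does. By the Lefschetz theorem, $\Sigma_b$ is connected and $\rH_1(\Sigma_b,\Z)\simeq\rH_1(F_b,\Z)$. Resolving Du Val singularities does not change $\rH_1$, which gives the statement about the Albanese torsor. Finally, $\eta=\theta-a$ is $\pi$-ample, so $f$ is finite on every fiber of $\pi$.
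\end{proof}

A fiber $\ell$ of $\Sigma^\circ\to Z^\circ$ satisfies $\Sigma\cdot\ell=-2$ and $\theta\cdot\ell=0$, so $\eta\cdot\ell=1$. Thus $f$ maps $\ell$ isomorphically onto a line. We obtain a morphism
\[
\varphi\colon Z^\circ\to\Gr
\]
to the Grassmannian of lines in $\PP^3$, and $\Sigma^\circ$ is the pullback of the universal line.

\begin{theorem}\label{thm:plucker}
The morphism $\varphi$ is dominant, and the Pl\"ucker coordinates pull back to a basis of $W_\tau$. Hence $W_\tau$ has base locus $B_\tau[2]$, and $\varphi=\psi$ under a linear isomorphism $\Gr\simeq Q$.
\end{theorem}

\begin{proof}
\emph{Step 1: dominance.} Let $b$ be general, let $x$ be a general point of $\Sigma_b$, and let $v$ span the tangent line at $x$ to the fiber of $\pi$. By \eqref{eq:forms}, $T_x\Sigma$ is the $\sigma$-orthogonal of $v$. The form $\sigma$ identifies $T_b\PP^3$ with $\rH^0(F_b,\Omega^1)$. Under this identification, $df(v)$ is the invariant form whose kernel at $x$ is $T_x\Sigma\cap T_xF_b=T_x\Sigma_b$. So the map sending $x$ to the line $\varphi(\pi(x))$ through $b$ is the Gauss map of $\Sigma_b$. The Gauss map of an irreducible ample divisor is dominant \cite[\S4.4]{BiL}. Hence $\varphi$ is dominant.

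\emph{Step 2: the line bundle.} The class $\theta$ descends to a line bundle $H$ on $K$. The canonical bundles of $M$ and $Z^\circ$ are trivial, so $\omega_{\Sigma^\circ/Z^\circ}=\OO(\Sigma)|_{\Sigma^\circ}$. The relative canonical bundle of the universal line is $\OO_{\PP^3}(-2)\otimes\OO_{\Gr}(1)$. Since $[\Sigma]+2\eta=2\theta$, it follows that
\[
\varphi^*\OO_{\Gr}(1)\simeq H^{\otimes2}|_{Z^\circ}.
\]
The bundle $\nu^*H$ is symmetric of class $2\Theta$, so it differs from $\OO(2\Theta)$ by a $2$-torsion bundle. Hence $\nu^*H^{\otimes 2}\simeq\OO(4\Theta)$, and $-1$ acts trivially on its fiber at $0$. By Hartogs' theorem, the Pl\"ucker coordinates extend to even sections of $\OO(4\Theta)$ on $B_\tau$. Let $W$ be their span. It has dimension six by Step 1, and it has no base point outside $B_\tau[2]$.

\emph{Step 3: vanishing.} Suppose that a section in $W$ does not vanish at some $p\in B_\tau[2]$. Then $\varphi$ extends over $p$. The relation $f(x)\in\varphi(\pi(x))$ holds on $\Sigma^\circ$, so by continuity it holds on $\pi^{-1}(p)$. Thus $f$ maps the threefold $\pi^{-1}(p)$ into a line. But $f$ is finite on it. So every section in $W$ vanishes on $B_\tau[2]$.

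\emph{Step 4: conclusion.} If $\tau$ lies in the dense open set of Lemma~\ref{lem:theta}(2), Steps 2 and 3 give $W=W_\tau$. For arbitrary non-split $\tau$, deform $M$ keeping $\theta$ and $a$ of type $(1,1)$. The base of this deformation is a neighborhood $V$ of $\tau$ in $\HH$. Both $f$ and $\pi$ deform over $V$. The identity $\nu^*=2\rho$ persists, so the torus over $\tau'\in V$ is $B_{\tau'}$, and Steps 1--3 apply to every member. The spaces $W$ and $W_{\tau'}$ form two holomorphic subbundles of rank six in the bundle with fibers $\rH^0(B_{\tau'},\OO(4\Theta))$. They agree on a dense subset of $V$, hence everywhere.

So $\varphi$ and $\psi$ differ by a linear change of coordinates. Since $\varphi$ is dominant, this change takes the quadric $\Gr$ to $Q$.
\end{proof}

\begin{theorem}\label{thm:albanese}
For either ruling $P$ of $Q$ and general $b\in P$, the variety $S_b$ is an irreducible surface of irregularity three. Over a dense open subset of $P$, the family $\Alb^1$ is isomorphic to a Lagrangian fibration $M_\tau\to P$ of OG6 type with primitive lattice $T_\tau$. For one ruling, independent of $\tau$, the $S_b$ are Lagrangian for $\omega$ and $M_\tau=M$. The other ruling is obtained by replacing $\tau$ with $\tau^g$.
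\end{theorem}

\begin{proof}
The lines through a point $b\in\PP^3$ form a plane in $\Gr=Q$. This identifies the base of $f$ with a ruling $P_1$. By Theorem~\ref{thm:plucker}, $\pi$ maps $\Sigma_b\cap\Sigma^\circ$ isomorphically onto $S_b$, compatibly with the variation of $b$. Take a resolution of $\Sigma$, and restrict to a dense open subset of $P_1$ over which it is smooth. By Lemma~\ref{lem:ample}, the induced map from its relative Albanese torsor to $M$ is an isomorphism after further shrinking. By \eqref{eq:forms}, the $S_b$ are Lagrangian for $\omega$.

On a tangent space of $Q$, a two-form which vanishes on the planes of both rulings is zero. Since $\psi$ is generically \'etale, $P_1$ is the only ruling whose surfaces are Lagrangian for $\omega$. So it does not depend on any choice made above. It is locally constant in $\tau$ by Step 4, hence constant on the connected non-split locus.

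By Lemma~\ref{lem:theta}(3), $g$ identifies the surfaces of the other ruling for $\tau$ with the surfaces of $P_1$ for $\tau^g$. Since $T_{\tau^g}\simeq T_\tau$, the theorem follows.
\end{proof}

\section{Twists of OG6 Lagrangian fibrations}\label{sec:twists}

We decide when a fibration has a section, and then prove the theorems of the introduction.

\subsection{Sections}

\begin{proposition}\label{prop:section}
A Lagrangian fibration $f\colon Y\to\PP^3$ of OG6 type has a meromorphic section if and only if there is a class $w\in\NS(Y)$ with $(w,\eta)=1$.
\end{proposition}

\begin{proof}
We start with one example. Let $(A,\theta)$ be a very general principally polarized abelian surface, and let $Y_0=\widetilde K_{(0,2\theta,0)}(A)\to|2\theta|$ be the support fibration. For $C\in|2\theta|$, the sheaf $\OO_C(\theta)$ has Euler characteristic $0$. Its proper pure quotients have the form $\OO_D(\theta)$, with $D$ a translate of the theta curve, and these have Euler characteristic $1$. So $\OO_C(\theta)$ is stable. These sheaves form a section $P_0\subset Y_0$ disjoint from the exceptional divisor.

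We have $\NS(Y_0)=U\oplus\Z a$ with $\eta\in U$. The class dual to a line in $P_0$ is orthogonal to $a$, so it is a vector $w_0\in U$, and $(w_0,\eta)=1$. By Voisin's theorem \cite{Voi92}, the Lagrangian submanifold $P_0$ deforms along all small deformations on which $w_0$ stays of type $(1,1)$.

Now consider all triples $(Y,f,w)$ with $w\in\NS(Y)$ and $(w,\eta)=1$. For each of them, $\rH^2(Y,\Z)\simeq\langle\eta,w\rangle\oplus T_\tau$ for some $\tau\in\HH$. Every $\tau$ occurs, by Theorem~\ref{thm:MR}. By Lemma~\ref{lem:torelli}(1), the existence of a meromorphic section depends only on $\tau$. Let $\HH_0\subset\HH$ be the interior of the set where one exists. By the example, $\HH_0$ is not empty.

Let $\tau$ be in the closure of $\HH_0$, and deform the corresponding triple over a ball $V$ around $\tau$. A member has a meromorphic section exactly when it carries an effective three-dimensional cycle of degree one against $\eta^3$. Cycles in a fixed cohomology class have locally bounded volume, so the components of the relative cycle space are proper over $V$ (see \cite{Fuj}). Hence the members with a section form a countable union of closed analytic subsets of $V$. This union contains a nonempty open set, so it is all of $V$. Thus $\HH_0$ is closed, and $\HH_0=\HH$. This proves that the condition is sufficient.

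Conversely, suppose that $f$ has a meromorphic section. Then some curve has positive degree against $\eta$. So $\NS(Y)$ contains a class of positive square, and $Y$ is projective. Choose $w\in\rH^2(Y,\Z)$ with $(w,\eta)=1$, and a twist $Y_s$ on which $w$ has type $(1,1)$. Then $Y_s$ is projective, and it has a rational section by the first part. Over a dense Zariski open subset of $\PP^3$, the fibrations $Y$ and $Y_s$ are abelian schemes with the same variation of Hodge structure. They are therefore algebraically isomorphic there \cite[4.4.3]{Del}. So $Y$ and $Y_s$ are birational over $\PP^3$, and $\NS(Y)$ contains a class as required.
\end{proof}

\subsection{The Albanese fibration and its twists}

\begin{proof}[Proof of Theorem~\ref{thm:A} and Theorem~\ref{thm:C}(1)--(3)]
By Theorem~\ref{thm:albanese}, we may assume that $M_\tau$ is the manifold $M$ of Proposition~\ref{prop:chamber}. The class $w=x_1y_1=(\theta+\delta)/2$ satisfies $(w,\eta)=1$. Put
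\[
s_0=-(\sigma_\tau,w)=-\tfrac12(\sigma_\tau,\delta),\qquad J_\tau=M_{s_0}.
\]
Then $w$ has type $(1,1)$ on $J_\tau$. So $J_\tau$ is projective, and $\rH^2(J_\tau,\Z)\simeq\langle\eta,w\rangle\oplus T_\tau$. By Proposition~\ref{prop:section}, $J_\tau$ has a rational section. Its smooth fibers are torsors under $\Alb^0$, as those of $M$ are. So it is isomorphic to $\Alb^0$ over a dense open subset of $P$. Together with Theorems~\ref{thm:plucker} and~\ref{thm:albanese}, this proves Theorem~\ref{thm:A} and Theorem~\ref{thm:C}(1).

The classes pairing to $1$ with $\eta$ are the $w+x+k\eta$ with $x\in T$ and $k\in\Z$. The twist $(J_\tau)_s$ has period $\sigma_\tau+(s_0+s)\eta$. So such a class has type $(1,1)$ on it exactly when $s=-(\sigma_\tau,x)$. Now (2) follows from Proposition~\ref{prop:section}.

Finally, $M=(J_\tau)_{-s_0}$ and $2s_0\in(\sigma_\tau,T)$. If $s_0=(\sigma_\tau,x)$ with $x\in T$, then $\delta+2x$ is a nonzero Hodge class. This proves (3).
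\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(4)]
The group $G\simeq(\Z/2)^4$ consists of the points $\lambda/2$ where $\lambda=p+\tau q$ has $p'\equiv p''$ and $q'\equiv q''$ modulo $2$. The characters $\chi_m$ of our six characteristics are trivial on such $\lambda$. So translation by $G$ preserves $\psi$. It therefore acts on $\Sigma^\circ$ over $P$, and it preserves $\sigma|_{\Sigma^\circ}$ by \eqref{eq:forms}.

For general $b$, the group $G$ acts faithfully on $S_b$, hence on its Albanese torsor $F_b$. The one-forms of $F_b$, restricted to $\Sigma_b$, are obtained by contracting $\sigma|_{\Sigma^\circ}$ with lifts of vectors in $T_bP$. So they are $G$-invariant, and $G$ acts on $F_b$ by translations. This embeds $G$ in the group of rational sections of $J_\tau$.

Translation by such a section is a birational automorphism of $J_\tau$ fixing $\eta$. By assumption $\NS(J_\tau)=\langle\eta,w\rangle\simeq U$, so it also fixes $w$. Hence $G$ lies in the kernel of the polarization which $w$ induces on the fiber $J_b$. The Fujiki relation gives $\int w^3\eta^3=24$, so this kernel has order $(24/3!)^2=16$. It therefore equals $G$, and $J_b/G$ is the dual of $J_b$.

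Applying the Lefschetz theorem to $\Sigma_b/G\subset F_b/G$ gives $\Alb^0(S_b/G)=J_b/G$. Dualizing, we get $\Pic^0(S_b/G)=J_b$, compatibly with the variation of $b$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The primitive lattice of $f$ is Hodge isometric to some $T_\tau$. If $\tau$ is non-split, then (1) holds by Lemma~\ref{lem:torelli}(2) and Theorem~\ref{thm:C}(1).

If $\tau$ is split, we may assume that $t=0$, by Lemma~\ref{lem:split}. Then
\[
T_\tau=\theta^\perp\oplus\langle-2\rangle,\qquad \theta^\perp\subset\rH^2(A,\Z),\qquad A=\C^2/(\Z^2+X\Z^2).
\]
Let $v=(0,2\theta,-2)$, and choose a $v$-generic polarization. The second cohomology of $\widetilde K_v(A)$ is $v^\perp\oplus\Z a$ \cite{PR}, and the support fibration has class $\pm(0,0,1)$. Its primitive lattice is therefore $\theta^\perp\oplus\Z a\simeq T_\tau$. So (2) holds by Lemma~\ref{lem:torelli}(2).

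The two cases exclude each other, because twists and bimeromorphic maps preserve the primitive lattice.

For the last statement, let $\tau$ and $\tau'$ be non-split, and let $\gamma\colon T_\tau\to T_{\tau'}$ be a Hodge isometry. Replacing $\tau$ by $\tau^g$ if necessary, we may assume that $\gamma$ acts trivially on the discriminant group. Then $\gamma$ extends to an isometry of $L$ fixing $\theta$. Apply Proposition~\ref{prop:sing} to the identity and to $\gamma$. We get isomorphisms $B_\tau\simeq B\simeq B_{\tau'}$, and both principal polarizations correspond to $\frac12\nu^*\theta$.
\end{proof}

\end{document}
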